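# Non-integral surgery and non-Haken three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed irreducible non-Haken three-manifold is obtained by non-integral surgery on only finitely many knots in $S^3$. More generally, only finitely many one-cusped hyperbolic manifolds have two prescribed non-Haken fillings at distance at least two. The bound two is sharp. The main case is distance exactly two, which includes the homology spheres obtained by $\pm\frac12$-surgery.

## 1. Introduction

Let $K$ be a knot in $S^3$ and let $Y=S^3_{p/q}(K)$, with $q\ge1$. The core of the surgery is a knot in $Y$ with the same exterior $M$ as $K$. For a slope $\gamma$ on $\partial M$ write $M(\gamma)$ for the Dehn filling, and write $\Delta(\gamma,\gamma')$ for the geometric intersection number of two slopes. Then $S^3$ and $Y$ are fillings of $M$ at distance $q$. All three-manifolds in this paper are orientable. A closed one is *non-Haken* if it is irreducible and contains no orientable incompressible surface of positive genus. In particular $S^3$ is non-Haken.

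Problem 3.6(D) of [Ki] asks whether one manifold can be obtained by $n$-surgery on infinitely many knots. The answer is positive for every integer $n$, by Osoinach [Os] and Abe, Jong, Luecke and Osoinach [AJLO]. For every non-integral slope, pairs of knots with a common surgery are constructed in [HPW], but to our knowledge it has been open whether there are infinite families. Cooper and Lackenby [CL] exclude them for hyperbolic knots when $q>22$, and Gainullin [Ga] excludes them for alternating knots. Baker, Gordon and Luecke [BGL] bound the bridge number of the core of a non-integral hyperbolic surgery. We settle the question for all non-integral slopes when $Y$ is non-Haken. The Haken case is not covered by our argument.

**Theorem 1.1.** *Let $Y_1$ and $Y_2$ be closed non-Haken three-manifolds. Up to homeomorphism there are only finitely many one-cusped hyperbolic manifolds $M$ having slopes $\alpha,\beta$ with*
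$$M(\alpha)\cong Y_1,\qquad M(\beta)\cong Y_2,\qquad \Delta(\alpha,\beta)\ge2 .$$

This fails at distance one. Teragaito [Te] found infinitely many hyperbolic knots whose $4$-surgery is the same non-Haken Seifert space.

**Corollary 1.2.** *A closed non-Haken three-manifold $Y$ is obtained by non-integral surgery on only finitely many knots in $S^3$.*

*Proof.* Suppose that $Y\cong S^3_{p/q}(K)$ with $q\ge2$, so that $|p|=|H_1(Y)|$. There are finitely many hyperbolic $K$, by Theorem 1.1 and [GL].

If $K$ is the nontrivial torus knot $T_{r,s}$, then by [Mo] either $|p-qrs|=1$, or $Y$ is a Seifert space with three exceptional fibers, two of which have orders $|r|$ and $|s|$. Both cases leave finitely many pairs $(r,s)$.

If $K$ is a satellite, an essential torus in its exterior compresses in both $S^3$ and $Y$. By [CGLS, Theorem 2.0.1] and [Go, §7], $K$ is an $(r,s)$-cable, with winding number $s\ge2$, of a nontrivial knot $J$. Moreover $|p-qrs|=1$ and $Y\cong S^3_{p/qs^2}(J)$. Thus $q|rs|\le|p|+1$. We repeat the argument with $J$. The denominator grows at each step, so after boundedly many steps we reach one of the finitely many hyperbolic or torus knots above. ∎

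The substance of the proof is a bound on the volume of $M$. In section 2 we count the characters of $M$ which come from the two fillings, following [CGLS] and [BZ]. At distance at least three this bounds the degree of the character curve, and the volume bound follows quickly in section 3. At distance two the count gives no such bound. It only controls one particular function on the curve, which we study in section 4. In section 5 we use results of Hodgson–Kerckhoff and Agol to show that this function cannot degenerate to a constant. In section 6 we combine this with the arithmetic Hodge index theorem to bound the volume. Section 7 passes from bounded volume to finiteness.

## 2. Counting the characters of the two fillings

Fix $Y_1$ and $Y_2$, let $(M,\alpha,\beta)$ be as in Theorem 1.1, and put $\Delta=\Delta(\alpha,\beta)$. We orient slopes and regard them as primitive elements of $H_1(\partial M)=\pi_1(\partial M)$. Since $Y_1$ is non-Haken, $b_1(M)=1$.

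For $\gamma\in H_1(\partial M)$ let $f_\gamma=\operatorname{tr}_\gamma^2-4$, a function on the $SL_2(\mathbb C)$-character variety of $M$. A *norm curve* is a one-dimensional component of this variety which contains an irreducible character and on which $f_\gamma$ is non-constant for all $\gamma\ne0$. The component through a lift of the holonomy is a norm curve, called the canonical curve. Its Galois conjugates are also norm curves. We take points $x$ on smooth projective models, and write $Z_x(f)\ge0$ for the order of the zero of $f$ at $x$.

We recall three facts from [CGLS].

**(A)** (§1.3.) Suppose that $\pi_1(M)$ is represented in $SL_2$ of a field with a discrete valuation $\nu$. If a slope $\gamma$ has $\nu(\operatorname{tr}\gamma)\ge0$, and another peripheral element has trace of negative valuation, then $\gamma$ is a boundary slope.

**(B)** (Theorem 2.0.3.) If $\gamma$ is a boundary slope, then either $M(\gamma)$ is Haken or reducible, or $M$ contains a closed surface which is incompressible in $M(\gamma')$ whenever $\Delta(\gamma,\gamma')>1$.

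**(C)** (Propositions 1.5.2 and 1.6.1; see [BZ, §4] for general curves.) Suppose that the slope $\gamma$ is not a boundary slope, and that $Z_x(f_\gamma)>Z_x(f_\kappa)$ for some $\kappa\neq0$ and some point $x$ of a norm curve. If $x$ is an ideal point, then $M$ contains a closed surface which is incompressible in $M(\gamma)$. Otherwise $x$ gives the character of a representation with $\rho(\gamma)=\pm I$.

By (B), neither $\alpha$ nor $\beta$ is a boundary slope. Call $x$ a *filling point* if it gives the character of a representation sending $\alpha$ or $\beta$ to $\pm I$.

**Lemma 2.1.** *There is a number $N=N(Y_1,Y_2)$ such that for every finite set of norm curves, every $\kappa\ne0$ and $\gamma\in\{\alpha,\beta\}$,*
$$\sum_x\max\{0,\,Z_x(f_\gamma)-Z_x(f_\kappa)\}\le N .$$
*Only filling points contribute to the sum.*

*Proof.* The last statement is (C). We bound the sum for $\gamma=\alpha$.

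Fix a presentation of $\pi_1(Y_1)$ with $e$ generators. Let $R_1\subset SL_2^e$ be the subscheme on which every relator is a scalar matrix. The ring $\mathcal O(R_1)^{SL_2}$ has finite dimension $N_1$. Otherwise $\pi_1(Y_1)$ would have a curve of $PSL_2(\mathbb C)$-characters, and $Y_1$ would contain an essential surface [BZ, §4].

Let $R$ be the representation scheme of $\pi_1(M)$ and put $w_\gamma=\rho(\gamma)-\rho(\gamma)^{-1}$. Let $\mathcal B$ be the ring of invariants of the subscheme
$$\{(\rho,t)\mid w_\alpha=t\,w_\kappa\}\subset R\times\mathbb A^1 .$$
Taking invariants is exact. Hence $\operatorname{Spec}\mathcal B$ is closed in the product of the character scheme with $\mathbb A^1$, and $\mathcal B/t\mathcal B$ is the ring of invariants of $\{w_\alpha=0\}\subset R$.

On this last scheme $\rho(\alpha)=\pm I$. Evaluation on $\alpha$ and on lifts of the $e$ generators embeds it equivariantly as a closed subscheme of $R_1\times\{\pm I\}$. Therefore $\dim\mathcal B/t\mathcal B\le2N_1$.

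Where $f_\kappa\neq0$, the commuting traceless matrices $w_\alpha$ and $w_\kappa$ satisfy $w_\alpha=tw_\kappa$. Here $t=\operatorname{tr}(w_\alpha w_\kappa)/\operatorname{tr}(w_\kappa^2)$, and $t^2=f_\alpha/f_\kappa$. The closure $\Gamma$ of the graph of $t$ over our curves is thus a reduced curve in $\operatorname{Spec}\mathcal B$. The number of zeros of $t$ on the normalization of $\Gamma$ is $\dim\mathcal O(\Gamma)/(t)\le2N_1$. So the sum is at most $4N_1$. ∎

For a non-empty finite set of norm curves let $\|\gamma\|$ be the total degree of $f_\gamma$. This extends to a norm on $H_1(\partial M;\mathbb R)$ by [CGLS, §1.4]. Put
$$s=\sum_x\min_{\gamma\ne0}Z_x(f_\gamma).$$
Passing to eigenvalues shows that the minimum at $x$ is attained by one of the two elements of any basis. Lemma 2.1 therefore gives $\|\alpha\|,\|\beta\|\le s+N$. Also $\|\gamma\|\ge s$ for all integral $\gamma\ne0$.

**Lemma 2.2.** *If $\Delta\ge3$, then $s\le2N$ and $\|\alpha\|,\|\beta\|\le3N$. Moreover, the canonical curve contains a filling point.*

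*Proof.* There is an integral class $(\beta+j\alpha)/\Delta$ with $|j|\le\Delta/2$. Since $j$ is prime to $\Delta$, we have $|j|\le(\Delta-1)/2$. It follows that
$$s\le\tfrac23\max\{\|\alpha\|,\|\beta\|\}\le\tfrac23(s+N),$$
which gives the bounds. For the canonical curve alone, the holonomy makes $s$ positive. Then $\max\{\|\alpha\|,\|\beta\|\}>s$, so some point contributes to a sum in Lemma 2.1. ∎

## 3. The volume function and fillings at large distance

For meromorphic functions $f,g$ on a Riemann surface put
$$\eta(f,g)=\log|g|\,d\arg f-\log|f|\,d\arg g .$$
This form is antisymmetric and additive under products in each variable. Guilloux and Marché [GM] study its primitives by means of the identity
$$*\eta(f,g)=\log|f|\,d\log|g|-\log|g|\,d\log|f|, \tag{1}$$
which we will also use repeatedly. We denote the Laplacian by $\nabla^2$.

Choose a basis $\gamma_1,\gamma_2$ of $H_1(\partial M)$. Consider the triples $(\chi,m,l)$, where $\chi$ is a character and
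$$\chi(i\gamma_1+j\gamma_2)=m^il^j+m^{-i}l^{-j}\quad\text{for all }i,j.$$
They form a variety defined over $\mathbb Q$, of degree two over each norm curve. We call the smooth projective models of its components over norm curves *eigenvalue curves*.

Let $X$ be the eigenvalue curve through the holonomy $x_0$. Change the signs of the functions $m,l$ so that $m(x_0)=l(x_0)=1$, and write $m=e^u$, $l=e^v$ near $x_0$. By [NZ], $u$ is a local coordinate and
$$v=\tau u+au^3+O(u^5), \tag{2}$$
where $\tau$ is the cusp shape. We order the basis so that $\operatorname{Im}\tau>0$.

Let $V$ be half the volume of a representation, and put $T=\frac12\operatorname{vol}(M)$. We use the following standard properties [CCGLS, Du, Fr, BBI, GM].

**(D)** On every eigenvalue curve $V$ is a continuous function with $|V|\le T$, and $dV=\eta(m,l)$ away from the zeros and poles of $m$ and $l$. We have $V(x_0)=T$. If $\rho(\gamma)=\pm I$ for a slope $\gamma$, the volume of $\rho$ is that of the induced $PSL_2(\mathbb C)$-representation of $M(\gamma)$, and is thus bounded in terms of the Gromov norm of $M(\gamma)$.

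In particular $|V|\le V_0$ at all filling points, where $V_0=V_0(Y_1,Y_2)$.

The next count is familiar from the theory of amoebas; see [Mi].

**Lemma 3.1.** *Let $f,g$ be non-constant meromorphic functions on a compact connected Riemann surface, and fix an angle $\vartheta_1$. For all but finitely many angles $\vartheta_2$, at most $2\deg f\deg g$ points satisfy $f\in e^{i\vartheta_1}\mathbb R^*$ and $g\in e^{i\vartheta_2}\mathbb R^*$.*

*Proof.* Let $\Gamma\subset\mathbb P^1\times\mathbb P^1$ be the image of $(f,g)$. Such points map to the intersection of $\Gamma$ with its image under $(x,y)\mapsto(e^{2i\vartheta_1}\bar x,e^{2i\vartheta_2}\bar y)$. If the two curves differ, Bézout's theorem gives the bound. If they agreed for infinitely many $\vartheta_2$, then $\Gamma$ would be invariant under infinitely many rotations of the second factor, and $f$ or $g$ would be constant. ∎

**Lemma 3.2.** *Suppose in addition that $f,g$ have degree at most $d$, and that $\eta(f,g)=dE$ for a continuous function $E$. Then $\max E-\min E\le Cd^2$ for a universal constant $C$.*

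*Proof.* Write $(\log|f|,\log|g|)=r(\cos\vartheta,\sin\vartheta)$. By (1),
$$*dE=r^2d\vartheta,\qquad d*dE=2\,d\log|f|\wedge d\log|g|=2\,d\arg f\wedge d\arg g .$$
Lemma 3.1 gives $\int|d*dE|\le16\pi^2d^2$.

For almost every $t$ between the extreme values of $E$, the level $\Gamma_t=\{E=t\}$ is regular and avoids the zeros and poles of $f,g$. The form $*dE$ is nowhere zero on $\Gamma_t$, and has constant sign for the boundary orientation of $\{E\ge t\}$. Hence
$$\int_{\Gamma_t}|d\vartheta|\ge2\pi,\qquad\int_{\Gamma_t}r^2|d\vartheta|\le16\pi^2d^2 .$$
Hölder's inequality gives $\int_{\Gamma_t}r^{-1}|d\vartheta|\ge(2\pi)^{3/2}/(4\pi d)$.

The integral of the left side over $t$ is the surface integral of $r|d\vartheta|^2$. The function $r$ is subharmonic away from the zeros and poles, and $\nabla^2r=r|d\vartheta|^2$ where $r>0$. So this integral is at most the total flux of $r$, which is
$$2\pi\sum_x|(\operatorname{ord}_xf,\operatorname{ord}_xg)|\le8\pi d .$$
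Comparing the two estimates proves the lemma. ∎

Suppose that $\Delta\ge3$. By Lemma 2.2 the eigenvalues $f,g$ of $\alpha,\beta$ have bounded degree on $X$, and $X$ contains a filling point. Since $\eta(f,g)=\pm\Delta\,dV$, Lemma 3.2 bounds $T-V_0$. This gives the first case of the volume bound.

**Proposition 3.3.** *If $\Delta\ge3$, then $\operatorname{vol}(M)$ is bounded in terms of $Y_1$ and $Y_2$.*

## 4. New coordinates at distance two

In sections 4 to 6 we assume that $\Delta=2$. We use the basis
$$\gamma_1=\tfrac12(\alpha+\beta),\qquad\gamma_2=\tfrac12(\alpha-\beta).$$
Replacing $\beta$ by $-\beta$ if necessary, we have $\operatorname{Im}\tau>0$. Replacing $(\alpha,\beta)$ by $(-\beta,\alpha)$ changes $\tau$ to $-1/\tau$ and exchanges the two fillings, so we may also assume that $|\tau|\ge1$.

Define
$$k=\frac{m-m^{-1}}{l-l^{-1}},\qquad z=\frac{1+ml}{m+l}.$$
Then $k(x_0)=1/\tau$ and $z(x_0)=1$. The traces are recovered by
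$$m+m^{-1}=z+z^{-1}+k(z-z^{-1}),\qquad l+l^{-1}=z+z^{-1}+k^{-1}(z-z^{-1}). \tag{3}$$
Up to sign, $A=ml$ and $B=m/l$ are eigenvalues of $\alpha$ and $\beta$. Put
$$P=\frac{A-A^{-1}}{l-l^{-1}},\qquad Q=\frac{B-B^{-1}}{l-l^{-1}} .$$
Direct computation gives
$$k^2-1=PQ,\quad 1+kA^{\pm1}=m^{\pm1}P,\quad 1-kB^{\pm1}=-m^{\pm1}Q,\quad z^2=-\frac PQ\cdot\frac{1-k}{1+k}. \tag{4}$$

Let $\mathbf X$ be the irreducible smooth projective curve over $\mathbb Q$ whose complex components are the Galois conjugates of $X$.

**Lemma 4.1.**

1. *Let $\nu$ be a discrete valuation of $\mathbb Q(\mathbf X)$, or of the function field of an eigenvalue curve. If $\nu(k)=0$, then $\nu(m)=\nu(l)=0$. If also $\nu(1\pm k)=0$, then $\nu(z)=0$.*
2. *The function $k$ is non-constant on every eigenvalue curve, and the sum of its degrees over all of them is at most $N$.*
3. *Every point with $k=\pm1$ is a filling point.*

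*Proof.* Suppose that $\nu(k)=0$ and that one of $\nu(m),\nu(l)$ is non-zero. The definition of $k$ forces $|\nu(m)|=|\nu(l)|$, so $\nu(A)=0$ or $\nu(B)=0$. Extend $\nu$ to a finite extension over which the generic character comes from a representation. By (A), $\alpha$ or $\beta$ is a boundary slope, a contradiction. The assertion about $z$ follows from the equation
$$(1+k)z^2-(m+m^{-1})z+(1-k)=0 .$$

Since $m$ has a pole, part 1 shows that $k$ is non-constant. At a zero of $k^2-1=PQ$ the functions $m,l$ are finite and non-zero. We have $P^2=f_\alpha/f_{\gamma_2}$ and $Q^2=f_\beta/f_{\gamma_2}$. By Lemma 2.1 these zeros are filling points, and there are at most $2N$ of them counted with multiplicity. ∎

Next we find a primitive of $\eta(k,z)$, by the dilogarithm method of [BRV]. Let $D$ be the Bloch–Wigner function. It is continuous on $\mathbb P^1$, and satisfies $|D|<1.02$ and $dD(t)=-\eta(t,1-t)$. From (4) we obtain
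$$\begin{aligned}
-d\big(D(kB)+D(k/B)\big)&=2\eta(k,Q)+2\eta(m,l),\\
-d\big(D(-kA)+D(-k/A)\big)&=2\eta(k,P)-2\eta(m,l),\\
2\eta(k,z)&=\eta(k,P/Q)-dD(k)+dD(-k).
\end{aligned}$$
Therefore the continuous function
$$U=V+\tfrac14\big(D(kB)+D(k/B)-D(-kA)-D(-k/A)-2D(k)+2D(-k)\big)$$
satisfies $dU=\eta(k,z)$ and $|U-V|<3$.

The expression in parentheses vanishes when $m=l=1$, so $U(x_0)=T$. If $e^{-1}\le|k|\le e$ and $z$ is close to $1$, then $m$ and $l$ are close to $1$ by (3). In that case $U$ is close to $V$, which is at most $T$. We record this as follows.

**Lemma 4.2.** *For every $\epsilon>0$ there is $\epsilon'>0$, independent of $M$, such that $|z-1|\ge\epsilon'$ wherever $e^{-1}\le|k|\le e$ and $U\ge T+\epsilon$.*

From now on write $\log k=b+i\theta$ and $\log z=h+i\varphi$. Then
$$dU=h\,d\theta-b\,d\varphi,\qquad *dU=b\,dh-h\,db=b^2\,d(h/b). \tag{5}$$
By Lemma 4.1, $z$ has no zeros or poles on $\{0<|k|<1\}$.

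For a non-constant function $f$ on $\mathbf X$, let $\mu_f$ be the pull-back to $\mathbf X(\mathbb C)$ of the uniform probability measure on the unit circle. It has mass $\deg f$, and equals $\frac1{2\pi}\nabla^2\log^+|f|$ away from the poles. Put
$$d=\deg_{\mathbf X}z,\qquad\mathfrak m=\int\log^+|z|\,d\mu_k .$$

**Lemma 4.3.** *For every $\delta\in(0,1)$ there is $C_\delta$, depending only on $\delta$ and $N$, such that*
$$\mathfrak m\le2(N+1)\,\delta d+C_\delta(T+3).$$

*Proof.* Put $\sigma=h/b$ on $\{|k|<1\}$. It extends continuously to the zeros of $k$, where its value is $\operatorname{ord}z/\operatorname{ord}k\in[-d,d]$.

By (5), $d(b^{-2}*dU)=0$. Let $\psi(b)$ be a cut-off function supported in $(-3\delta,-\delta/2)$ and equal to $1$ on $[-2\delta,-\delta]$. Multiplying the equation by $\psi^2U$ and integrating by parts gives
$$\int\psi^2b^{-2}|dU|^2\le4\int U^2b^{-2}|d\psi|^2\le C_\delta(T+3)^2 ,$$
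since $\deg k\le N$. By the coarea formula and the Cauchy–Schwarz inequality, there is a regular value $b_0\in(-2\delta,-\delta)$ with
$$\int_{\{b=b_0\}}|d\sigma|\le C_\delta(T+3).$$

Let $G$ be a component of $\{b<b_0\}$. It contains a zero of $k$. Let $\xi\ge0$ be a smooth function on $\mathbb R$ which vanishes near $\sigma(\partial G)$ and near the values of $\sigma$ at the zeros of $k$. Stokes' theorem gives
$$0=\int_Gd\big(U\xi(\sigma)\,d\sigma\big)=\int_G\xi(\sigma)\,b^2|d\sigma|^2 .$$
As $\sigma$ is real analytic away from the zeros of $k$, all but finitely many of its values on $G$ are therefore taken on $\partial G$. So the interval $\sigma(\overline G)$ has length at most $C_\delta(T+3)$. It follows that on $\{b=b_0\}$,
$$|h|\le2\delta\big(d+C_\delta(T+3)\big).$$

Finally, consider the function $t\mapsto\frac1{2\pi}\int_{\{b=t\}}\log^+|z|\,d\theta$. Its derivative is the $\mu_z$-mass of $\{b<t\}$ minus the number of poles of $z$ there, and so lies in $[-d,d]$. Comparing its values at $b_0$ and $0$ gives the lemma. ∎

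## 5. The eigenvalue curve near the complete structure

We need control of $X$ near $x_0$ which does not depend on the volume. It comes from the following results.

**(E)** ([HK2, §§1 and 5].) The generalized Dehn filling coefficient $(p,q)\in\mathbb R^2$ is defined by $pu+qv=\pi i$. Its normalized length is $|p+q\tau|/\sqrt{\operatorname{Im}\tau}$. Every coefficient of normalized length greater than $7.5832$ is reached by deforming the complete structure along the ray from infinity. The structures along these rays are locally parametrized by their coefficients, and $v/u$ is not real for any of them.

**(F)** ([HK1, Theorem 2.7].) Consider a smooth family of hyperbolic cone structures with cone angle $\omega\le2\pi$ along a knot of length $L$. If the knot has an embedded tube of radius $R$, then
$$\Big|\frac\omega L\frac{dL}{d\omega}-1\Big|\le\frac1{\sinh^2R}.$$

**(G)** ([Ag].) For each $c<2\pi$, the one-cusped hyperbolic manifolds whose maximal cusp torus has area at most $c$ (equivalently, cusp volume at most $c/2<\pi$) are Dehn fillings of finitely many hyperbolic manifolds. In particular their volumes are bounded.

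**Lemma 5.1.** *The function $t=v-\bar\tau u$ has a holomorphic inverse near $x_0$ which is defined on the disk $|t|<\frac\pi8\sqrt{\operatorname{Im}\tau}$. On this disk $|v-\tau u|\le|t|$.*

*Proof.* The coefficients of normalized length at least $8$, together with $\infty$, form a closed disk. By (E) and continuation along rays, it maps to $X$ by a local homeomorphism. Give it the induced complex structure.

On this disk $\operatorname{Im}(v/u)>0$. Hence $t'=v-\tau u$ satisfies $|t'|\le|t|$, and the only zero of $t$ is a simple zero at the center. With $c=p+q\tau$, the equation for the coefficient reads
$$ct-\bar ct'=-2\pi\operatorname{Im}\tau .$$
Thus $|t|\ge\pi\operatorname{Im}\tau/|c|$, which equals $\frac\pi8\sqrt{\operatorname{Im}\tau}$ on the boundary. The argument principle finishes the proof. ∎

**Lemma 5.2.** *If $\mathcal A$ is the area of the maximal cusp torus and $a$ is the coefficient in (2), then $\mathcal A\,|a|\le2(\operatorname{Im}\tau)^2$.*

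*Proof.* The cone structure with small angle $\omega$ and meridian $\gamma_1$ has $u=i\omega/2$. Thus
$$L=2|\operatorname{Re}v|=\omega\operatorname{Im}\tau-\tfrac14\omega^3\operatorname{Im}a+O(\omega^5),$$
and
$$\frac\omega L\frac{dL}{d\omega}-1=-\frac{\operatorname{Im}a}{2\operatorname{Im}\tau}\,\omega^2+O(\omega^4).$$
As $\omega\to0$, we may choose embedded tubes whose boundaries converge to any given embedded horospherical torus. If this torus has area $\mathcal A'$, the meridian length $\omega\sinh R$ tends to $\sqrt{\mathcal A'/\operatorname{Im}\tau}$. Applying (F) and letting $\mathcal A'\to\mathcal A$, we get
$$\mathcal A\,|\operatorname{Im}a|\le2(\operatorname{Im}\tau)^2 .$$

Apply this to an oriented basis beginning with $p\gamma_1+q\gamma_2$. With $c=p+q\tau$, the change of basis replaces $a$ by $a/c^4$ and $\operatorname{Im}\tau$ by $\operatorname{Im}\tau/|c|^2$. The arguments of the numbers $c$ are dense, so the lemma follows. ∎

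Now suppose that $(M_n,\alpha_n,\beta_n)$ is a sequence with $\Delta=2$ and $T_n\to\infty$.

By [FKP, Theorem 1.1], filling along a slope of length $\ell>2\pi$ gives a hyperbolic manifold of volume at least $(1-(2\pi/\ell)^2)^{3/2}\operatorname{vol}(M_n)$. So $\alpha_n$ and $\beta_n$ eventually have length at most $7$ on the maximal cusp torus. Every slope on that torus has length at least $1$. After passing to a subsequence, $\tau_n$ therefore converges to some $\tau_\infty$ in the upper half-plane, with $|\tau_\infty|\ge1$.

By Lemma 5.1 and Montel's theorem we may assume that $u_n$ and $v_n$ converge, as functions of $t$, on a neighborhood of a fixed closed disk $\mathbb D$. Take $\mathbb D$ small. Then it embeds in every $X_n$, and $k_n,z_n$ converge on it to holomorphic functions $k_\infty,z_\infty$ without zeros. The identity
$$z-1=\frac{(m-1)(l-1)}{m+l}$$
shows that $z_\infty=1$ only at the center. By (5), $U_n-T_n$ is uniformly bounded on $\mathbb D$.

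**Proposition 5.3.** *The function $k_\infty$ is not constant.*

*Proof.* Otherwise $\sinh v=\tau_\infty\sinh u$ in the limit, and so $a_n\to(\tau_\infty-\tau_\infty^3)/6$. We have $|\tau_\infty|\ge\operatorname{Im}\tau_\infty$ and $|1-\tau_\infty^2|\ge2\operatorname{Im}\tau_\infty$. Lemma 5.2 then gives
$$\limsup\mathcal A_n\le\frac{12(\operatorname{Im}\tau_\infty)^2}{|\tau_\infty|\,|1-\tau_\infty^2|}\le6<2\pi .$$
By (G) the volumes are bounded, a contradiction. ∎

## 6. The volume bound at distance two

We continue with the sequence of the previous section and omit the index $n$. Constants are independent of $n$, and statements are made for large $n$. We first show that $d=O(T)$. We then show that $U$ loses only a small fraction of $T$ between $x_0$ and a filling point.

The arithmetic input is the following equidistribution estimate. Such a use of heights goes back to [SUZ]; compare [FR] for quantitative versions on $\mathbb P^1$.

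**Lemma 6.1.** *Let $e=\deg_{\mathbf X}k$. Every real Lipschitz function $F$ on $\mathbf X(\mathbb C)$ satisfies*
$$\Big(\frac1e\int F\,d\mu_k-\frac1d\int F\,d\mu_z\Big)^2\le\frac{\mathfrak m}{\pi ed}\int|dF|^2 .$$

*Proof.* Consider the characteristic polynomial of $z$ over $\mathbb Q(k)$. By Lemma 4.1 its coefficients have poles only at $k=0,\infty,\pm1$. The same lemma shows that they are integral for the Gauss valuation of $\mathbb Q(k)$ at every prime, since $k$ and $1\pm k$ are units for these valuations.

Clear denominators with the smallest possible powers of $k$ and $k\pm1$. We obtain a primitive integer polynomial which defines the push-forward of $\mathbf X$ to $\mathbb P^1\times\mathbb P^1$. Its leading coefficient in $z$ is a product of such powers. By Jensen's formula its logarithmic Mahler measure is $\mathfrak m$.

Take a regular model of $\mathbf X$ over $\mathbb Z$ on which $k$ and $z$ are morphisms. Let $\bar L_k$ and $\bar L_z$ be the pull-backs of $\mathcal O(1)$ with its canonical maximum metric. Their curvatures are $\mu_k$ and $\mu_z$. These metrics are uniform limits of smooth semipositive ones, so arithmetic intersection numbers are defined [Zh]. The canonical height of $\mathbb P^1$ is zero, and that of a hypersurface in $\mathbb P^1\times\mathbb P^1$ is given by its Mahler measure [Ma]. Hence
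$$\bar L_k^2=\bar L_z^2=0,\qquad\bar L_k\cdot\bar L_z=\mathfrak m .$$

The Hodge index theorem of Faltings and Hriljac [Fa, Hr] says that a hermitian line bundle of degree zero on the generic fiber has non-positive self-intersection. The inequality passes to the limits of metrics just mentioned. By approximation and averaging, we may assume that $F$ is smooth and invariant under complex conjugation. Apply the theorem to $d\bar L_k-e\bar L_z$ with its metric multiplied by $\exp(-tF)$. For every real $t$ we get
$$-2ed\,\mathfrak m+2t\Big(d\int F\,d\mu_k-e\int F\,d\mu_z\Big)-\frac{t^2}{2\pi}\int|dF|^2\le0 .$$
The lemma says that the discriminant of this quadratic is non-positive. ∎

To use this estimate we need a region which carries a definite amount of $\mu_k$, and on which $\log|z|$ is bounded.

**Lemma 6.2.** *There are constants $c,C>0$ and Lipschitz functions $g$ on $X$ such that*
$$0\le g\le C,\qquad\int|dg|^2\le C,\qquad|h|\le C\ \text{ on }\operatorname{supp}g,\qquad\int g\,d\mu_k\ge c .$$

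*Proof.* Suppose first that $|\tau_\infty|=1$. Take a fixed bump function on $\mathbb D$ which is positive at the center. The function $k_\infty$ is non-constant and has modulus one there. Thus $\nabla^2\log^+|k_\infty|$ has positive mass in every neighborhood of the center, and the assertions follow from uniform convergence.

Now suppose that $|\tau_\infty|>1$. Shrink $\mathbb D$ so that $b\le-c_1<0$ on it. On its boundary $|z-1|>c_2>0$.

Lift the path $\varphi\mapsto e^{i\varphi}$, $\varphi\ge0$, through the branched cover $z$, starting at $x_0$. Along the lift $dU=-b\,d\varphi$, so $U$ increases strictly as long as $b<0$. The lift stays in $\mathbb D$ for $\varphi\le c_2$. At $\varphi=c_2$ we therefore have $U\ge T+2\epsilon$, where $\epsilon=c_1c_2/2$.

Since $z^{-1}(1)$ is finite, the lift eventually revisits a point. So $b$ cannot stay negative. Consequently, for every $\delta\in(0,c_1)$ there is a point $x_1$ with
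$$b(x_1)=-\delta,\qquad|z(x_1)|=1,\qquad U(x_1)\ge T+2\epsilon .$$
We will fix $\delta$ below. Let $\theta_1$ be an argument of $k(x_1)$.

By Lemma 4.2 there is a constant $c_3$ such that
$$\log\Big|\frac z{(z-1)^2}\Big|\le c_3-1-|h|\qquad\text{wherever }|b|\le1\text{ and }U\ge T+\epsilon .$$
Choose $\lambda\ge1$ with $\lambda\epsilon\ge c_3+1+\log4$, and put $r=1/(2\lambda)$. Let $\Omega\subset X$ be the preimage of the disk $|\log k-i\theta_1|<r$. On $\Omega\cap\{U\ge T+\epsilon\}$ define
$$S=\log\Big|\frac z{(z-1)^2}\Big|+\lambda\big(U-T-\epsilon-(\theta-\theta_1)h\big)-c_3 .$$
By (5),
$$d\big(U-(\theta-\theta_1)h\big)=-\operatorname{Im}\big((\log k-i\theta_1)\,d\log z\big).$$
So $S$ is harmonic away from the zeros and poles of $z$. Our choices give
$$S(x_1)\ge1,\qquad S\le-1-\tfrac12|h|+\lambda(U-T-\epsilon).$$

In particular $S$ is negative near $\{U=T+\epsilon\}$ and near the zeros and poles of $z$. Hence $S^+=\max\{S,0\}$, extended by zero, is locally Lipschitz and subharmonic on all of $\Omega$. Since $U<T+3$, we have $S^+\le3\lambda$, and $|h|\le6\lambda$ on the support of $S^+$.

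Let $S_*$ be the sum of $S^+$ over the fibers of $k$, with multiplicities. It is a continuous subharmonic function of $\log k$. It is at most $3\lambda N$ everywhere, and at least $1$ at $-\delta+i\theta_1$.

Consider the half-disk $\{b<0,\ |\log k-i\theta_1|<r/2\}$, with diameter $I$. For $\delta<r/2$, harmonic measure at $-\delta+i\theta_1$ has density at most $1/(\pi\delta)$ on $I$, and gives mass at most $3\delta/r$ to the semicircle. Therefore
$$1\le\frac1{\pi\delta}\int_IS_*\,d\theta+\frac{9\lambda N\delta}r .$$
The constants $\lambda$ and $r$ do not depend on $\delta$. Fix $\delta$ so small that the last term is at most $\frac12$. Then $\int_IS_*\,d\theta\ge\pi\delta/2$.

Take $g=\psi S^+$, where $\psi$ is a fixed cut-off function of $\log k-i\theta_1$, supported in the disk of radius $r$ and equal to $1$ on the disk of radius $r/2$. Then $\int g\,d\mu_k\ge\delta/4$. Subharmonicity gives
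$$\int\psi^2|dS^+|^2\le4\int(S^+)^2|d\psi|^2 .$$
The right side is bounded because $\deg k\le N$. This bounds the energy of $g$. ∎

**Proposition 6.3.** *The ratio $d/T$ is bounded along the sequence.*

*Proof.* Apply Lemma 6.1 to $F=g^2$, extended by zero to the other components. Its energy is bounded, and $\int F\,d\mu_k\ge c^2/N$.

The function $h$ is harmonic near the support of $g$, and bounded on that support. So $\int g^2|dh|^2\le4\int h^2|dg|^2$ is bounded. Hence
$$2\pi\int F\,d\mu_z=-\int\langle dF,dh^+\rangle\le2\,\|dg\|_2\,\|g\,dh\|_2$$
is bounded as well.

Suppose that $d/T\to\infty$ along a subsequence. Then the left side in Lemma 6.1 stays bounded away from zero. But $\mathfrak m/d\to0$ by Lemma 4.3, since $\delta$ is arbitrary there. This is a contradiction. ∎

It remains to reach a filling point. Put $W=T+4-U$, so that $W\ge1$. On $\{0<|k|<1\}$, equation (5) gives $\nabla^2W=2\langle db,dW\rangle/b$. Therefore
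$$\nabla^2\log(W|b|)=-\Big|\frac{dW}W-\frac{db}b\Big|^2\le0 . \tag{6}$$

By Proposition 5.3 there is a point $y_1\in\mathbb D$ with $0<|k_\infty(y_1)|<1$. The numbers $W(y_1)$ are bounded. Choose $b_1<\log|k_\infty(y_1)|$, and let $\delta>0$ be small.

By (6), the function $\log(2W|b|/\delta)$ is non-negative and superharmonic over the annulus $\{b_1<\log|k|<-\delta/2\}$. Let $J=[e^{-2\delta},e^{-\delta}]$, a real segment in this annulus. The harmonic measure of $J$ at $k(y_1)$, in the annulus slit along $J$, is bounded below independently of $n$. By the minimum principle there is a point $y_2\in X$ with
$$k(y_2)\in J,\qquad W(y_2)\le C'_\delta ,$$
where $C'_\delta$ does not depend on $n$.

Lift the real segment $[k(y_2),1]$ to a path from $y_2$ to a point $y_3$. Along this path $dU=-b\,d\varphi$ and $|b|\le2\delta$. By Lemma 3.1, almost every value of $\varphi$ modulo $\pi$ is taken at most $2Nd$ times on the path. Thus $\int|d\varphi|\le2\pi Nd$, and
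$$U(y_3)\ge T-C'_\delta-4\pi N\delta d .$$

On the other hand $k(y_3)=1$, so $y_3$ is a filling point by Lemma 4.1. Hence $U(y_3)\le V_0+3$. By Proposition 6.3 we may fix $\delta$ so that $4\pi N\delta d\le T/2$ along the whole sequence. Then $T\le2(C'_\delta+V_0+3)$, which contradicts $T\to\infty$.

Together with Proposition 3.3, this establishes the volume bound.

**Theorem 6.4.** *The manifolds $M$ in Theorem 1.1 have volume bounded in terms of $Y_1$ and $Y_2$.*

## 7. Finiteness for manifolds of bounded volume

*Proof of Theorem 1.1.* Suppose that there are infinitely many distinct manifolds $M_n$. By Theorem 6.4 and the Jørgensen–Thurston theorem [Th], we may assume that they are fillings of one hyperbolic manifold $M_\infty$ with cusps $0,1,\dots,r$, where $r\ge1$. For $i\ge1$ the cusp $i$ is filled along slopes $(p_{n,i},q_{n,i})\to\infty$.

The slopes $\alpha_n,\beta_n$ on cusp $0$ take finitely many values. Otherwise Thurston's Dehn surgery theorem would give infinitely many distinct closed fillings. So we may assume that they are constant.

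We use the coordinates of [NZ]. The characters of $M_\infty$ near a lift of the holonomy are irreducible, and are parametrized by small $(u_0,\dots,u_r)$, uniquely up to the signs of the coordinates. The eigenvalues on cusp $i$ are $\pm e^{u_i}$ and $\pm e^{v_i}$. Here $v_i=u_i\tau_i$, where $\tau_i$ is holomorphic, even in each variable, and not real. Moreover
$$\sum_{i=0}^rdu_i\wedge dv_i=0 . \tag{7}$$

After passing to a subsequence, the functions
$$G_{n,i}=\frac{p_{n,i}u_i+q_{n,i}v_i}{(p_{n,i}^2+q_{n,i}^2)^{1/2}}\qquad(1\le i\le r)$$
converge to $G_i=\hat p_iu_i+\hat q_iv_i$, where $(\hat p_i,\hat q_i)$ is a real unit vector. Both $(u_0,G)$ and $(u_0,G_n)$ are coordinate systems on a fixed neighborhood of the origin.

The $i$-th filling slope has eigenvalue $1$ exactly when $G_{n,i}$ lies in a certain arithmetic progression $\Lambda_{n,i}\subset\sqrt{-1}\,\mathbb R$, whose step tends to zero. If also $G_{n,i}\ne0$, the representation is diagonalizable on cusp $i$, so it kills that slope.

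Thus each small $g\in\prod_i(\Lambda_{n,i}\setminus\{0\})$ gives a disk $\{G_n=g\}$ of characters of $M_n$, parametrized by $u_0$. The character variety of $M_n$ has dimension at most one in this neighborhood, and $\tau_0$ is not real. So each disk lies on a norm curve of $M_n$. The number of distinct disks tends to infinity.

If $\Delta\ge3$, the center of each disk is a common zero of all the $f_\gamma$. This contradicts the bound $s\le2N$ of Lemma 2.2.

Let $\Delta=2$, and form $k$ and $z$ from $m=e^{u_0}$ and $l=e^{v_0}$. Suppose that $\partial k/\partial u_0$, taken at fixed $G$, is not identically zero. Then it is non-zero at some point where $u_0\neq0$ and all the $G_i$ are purely imaginary and non-zero. By the implicit function theorem, the value of $k$ at that point is taken on arbitrarily many of the disks when $n$ is large. This contradicts Lemma 4.1(2). Hence $k$ is a function of $G$ alone.

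By (3), $z$ is then non-constant on $\{G=0\}$. We use $(z,G)$ as coordinates near a generic point of this curve. Put
$$H_i=-\hat q_iu_i+\hat p_iv_i,\qquad\lambda_i=\partial\log k/\partial G_i .$$
The computation of $dU$ in section 4, with $d\log f\wedge d\log g$ in place of $\eta(f,g)$, gives $du_0\wedge dv_0=d\log k\wedge d\log z$. So (7) becomes
$$\sum_{i=1}^rdG_i\wedge(\lambda_i\,d\log z+dH_i)=0 .$$
The coefficient of $dG_i\wedge dz$ shows that
$$H_i=-\lambda_i(G)\log z+F_i(G) \tag{8}$$
for some holomorphic functions $F_i$.

Call a holomorphic function *algebraic* if it is algebraic over $\mathbb C(e^{u_0},\dots,e^{u_r})$. The functions $e^{v_i}$ and $z$ are algebraic. Hence $dz$, $dG_i$ and $dH_i$ have algebraic coefficients in the basis $du_0,\dots,du_r$. It follows that the derivations $\partial/\partial G_j$ preserve algebraic functions, and that every $G$-derivative of $H_i$ of positive order is algebraic.

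Restrict such a derivative to $\{G=0\}=\{u_1=\dots=u_r=0\}$. The result is an algebraic function of $z$. Since $\log z$ is transcendental, (8) shows that all derivatives of $\lambda_i$ of positive order vanish at $0$. Also $\lambda_i(0)=0$, because $k$ is even in each $G_i$. Thus $k$ is constant. It is then constant on an eigenvalue curve of $M_n$, which again contradicts Lemma 4.1(2). ∎
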